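\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\newcommand{\pp}{\mathbb P}
\newcommand{\zz}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\DD}{\mathfrak D}
\newcommand{\irr}{\mathrm{irr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Rational Connectedness of the Moduli Space of Curves of Genus 16}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space of curves of genus $16$, recently shown to be uniruled by Farkas and Verra, is rationally connected. The proof compares its maximal rationally connected fibration with pencils on complete intersections of four quadrics in $\pp^6$. Using pencils on surfaces of the same kind, we also prove that $\Mb_{13,5}$, $\Mb_{13,6}$, $\Mb_{14,4}$ and $\Mb_{15,3}$ are uniruled.
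\end{abstract}

\maketitle

\section*{Introduction}

Let $\Mb_{g,n}$ be the moduli space of stable $n$-pointed complex curves of genus $g$. A projective variety is \emph{uniruled} if a rational curve passes through its general point, and \emph{rationally connected} if a rational curve passes through two general points. For $\Mb_g$, the first property says that the general curve moves, with varying moduli, in a pencil on some surface. The second says that two general curves can be placed in the same pencil.

By work of Severi, Sernesi, Chang--Ran and Verra, $\Mb_g$ is unirational for $g\leq 14$; see \cite{Ve} and the references there. It is of general type for $g\geq 22$ \cite{HM,EH,FJP}. Bruno and Verra proved that $\Mb_{15}$ is rationally connected, and asked for which genera this property holds \cite[Problem 1.2]{BV}. To our knowledge, no larger genus has been added to the list since.

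Genus $16$ has received much attention. After Tseng \cite{Ts} found a gap in an argument of Chang and Ran, Farkas and Verra \cite{FV20} showed that $\Mb_{16}$ is not of general type, and Agostini and Barros \cite{AB} improved their bound on the Kodaira dimension. In the recent preprint \cite{FV26}, Farkas and Verra prove that the canonical class of $\Mb_{16}$ is not pseudo-effective, so that $\Mb_{16}$ is uniruled. For pointed curves of genus $13$, $14$ and $15$, the best uniruledness results we know of are those of Benzo \cite{Be} and Agostini--Barros \cite{AB}.

Our approach in genus $16$ is the following. Bruno and Verra join a general curve of genus $15$ to the boundary divisor $\Delta_\irr$ and then use that this divisor is unirational. In genus $16$ the divisor $\Delta_\irr$ is only known to be uniruled, and we argue instead with the maximal rationally connected fibration. If its base is not a point, a very general fiber is disjoint from some effective divisor. We show that this fiber meets $\Delta_\irr$, and hence contains one of the pencils with which Farkas and Verra sweep out $\Delta_\irr$. These pencils have degree zero on the canonical class. This fixes the slope of our divisor and makes the canonical class effective, contradicting \cite{FV26}.

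\begin{theorem}\label{thm:rc}
The moduli space $\Mb_{16}$ is rationally connected.
\end{theorem}

\begin{corollary}\label{cor}
One has $CH_0(\Mb_{16})\cong\zz$, and a resolution of $\Mb_{16}$ carries no non-zero holomorphic form of positive degree. Any finitely many smooth curves of genus $16$ without non-trivial automorphisms are fibers of a single morphism from a smooth projective surface to $\pp^1$.
\end{corollary}

The same surfaces give new results for pointed curves. These do not depend on the uniruledness of $\Mb_{16}$.

\begin{theorem}\label{thm:pointed}
The moduli spaces $\Mb_{13,5}$, $\Mb_{13,6}$, $\Mb_{14,4}$ and $\Mb_{15,3}$ are uniruled. The known range of uniruledness of $\Mb_{g,n}$ thus grows as follows:
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
 & Uniruled & Previously known \\ \hline
$g=13$ & $n\leq 6$ & $n\leq 4$ \\ \hline
$g=14$ & $n\leq 4$ & $n\leq 3$ \\ \hline
$g=15$ & $n\leq 3$ & $n\leq 2$ \\ \hline
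\end{tabular}
\end{center}
\end{theorem}

\subsection*{Curves on Intersections of Four Quadrics}

We use the standard divisor classes on $\Mb_{g,n}$, writing $\delta_{0:13}$ for $\delta_{0:\{1,3\}}$ and so on. The canonical class is
$$K_{g,n}=13\lambda+\psi_1+\dots+\psi_n-2\delta-\delta_{1:\emptyset},$$
see \cite{HM,Lo}. If $\pi$ forgets the last point, then away from curves with an elliptic tail
\begin{equation}\label{eq:forget}
K_{g,n+1}=\pi^*K_{g,n}+\omega_\pi,\qquad \omega_\pi=\psi_{n+1}-\textstyle\sum_{i\leq n}\delta_{0:\{i,n+1\}}.
\end{equation}
If $K_{g,n}$ is not pseudo-effective, neither is the canonical class of a resolution, and $\Mb_{g,n}$ is uniruled by \cite{BDPP}. We use the Brill--Noether and Gieseker--Petri theorems \cite{ACGH} freely.

Let $S\subset\pp^6$ be a smooth complete intersection of four quadrics, with hyperplane class $H$. It is simply connected, with $K_S=H$, $H^2=16$, $\chi(\OO_S)=8$ and $\chi_{\rm top}(S)=80$. If $C\subset S$ is a smooth curve and $\OO_C(1)=\omega_C\otimes A^{-1}$, then $\OO_C(C)=A$ by adjunction. Since $H^1(\OO_S)=0$, every divisor of $|A|$ is the base locus of a pencil in $|C|$.

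\begin{theorem}\label{thm:pencils}
Let $g\in\{14,15\}$ and $d=g-6$. Let $(C,A)$ be a general pair consisting of a curve of genus $g$ and a pencil $A\in W^1_d(C)$, and let $x_1+\dots+x_d\in|A|$ be general. Then $\omega_C\otimes A^{-1}$ embeds $C$ in $\pp^6$, and four general quadrics through $C$ meet in a smooth surface $S$. Every member of the pencil in $|C|$ with base points $x_1,\dots,x_d$ is irreducible and is either smooth or singular at a single node.
\end{theorem}

For $g=15$ the surface comes from \cite[Thm. 3.11]{BV}, and the statement on the pencil is due to Farkas and Verra \cite{FV20}, \cite[\S\S2--3]{FV26}. For $g=14$ the surface comes from the following result of Verra \cite{Ve}, recalled in \cite[(4.2)--(4.4)]{BV}. Let $B\subset\pp^6$ be a general curve of genus $8$, embedded by a general line bundle of degree $14$. Its ideal is generated by seven quadrics. Five general ones cut out $B\cup C$, with $C$ smooth of genus $14$ and degree $18$, and the general pair $(C,A)$ arises in this way. On the surface $S$ cut out by four of the five quadrics we have
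\begin{equation}\label{eq:B}
C\sim 2H-B,\qquad H\cdot B=14,\qquad B^2=0,\qquad C\cdot B=28,
\end{equation}
and $\OO_B(B)=\omega_B(-1)$ is a general line bundle of degree zero. In particular $h^0(\OO_S(B))=1$, so
\begin{equation}\label{eq:five}
\text{every $C'\in|C|$ lies on exactly five independent quadrics, and these cut out $C'+B$.}
\end{equation}
The stability of the members of pencils in genus $14$ is studied by degeneration in \cite{AB}. We give a direct proof of the statement we need in Section \ref{sec:singular}.

Let $Y\to\pp^1$ be the blow-up of $S$ at $x_1,\dots,x_d$, with exceptional sections $E_1,\dots,E_d$ and fiber class $F=C-\sum E_i$. Marking the first $n$ sections gives a rational curve $\Gamma_n$ in $\Mb_{g,n}$, with
\begin{equation}\label{eq:numbers}
\Gamma_n\cdot\lambda=8+(g-1)=g+7,\qquad \Gamma_n\cdot\delta_\irr=80+d+4(g-1)=5g+70,\qquad \Gamma_n\cdot\psi_i=1.
\end{equation}
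It meets no other boundary divisor, so
\begin{equation}\label{eq:KGamma}
\Gamma_n\cdot K_{g,n}=3g-49+n.
\end{equation}

For $1\leq n\leq d$, let $\mathcal W_n$ parametrize tuples $(C,A,x_1,\dots,x_n)$, where $|A|$ is a simply branched pencil of degree $d$ and the $x_i$ are distinct points of a reduced fiber. The Hurwitz space is irreducible and the monodromy group of such a cover is $S_d$. Hence $\mathcal W_n$ is irreducible, of dimension $4g-16=\dim\MM_{g,g-13}$. The map $\mathcal W_{g-13}\to\MM_{g,g-13}$ is dominant: this is clear for $g=14$, and for $g=15$ see \cite[\S3]{FV26} or the proof of Lemma \ref{lem:35}. So the curves $\Gamma_{g-13}$ cover $\Mb_{g,g-13}$, and the curves $\Gamma_{g-12}$ sweep out a prime divisor
$$\DD_g\subset\Mb_{g,g-12},$$
the closure of the image of $\mathcal W_{g-12}$.

Section \ref{sec:rc} contains the proofs of Theorem \ref{thm:rc} and Corollary \ref{cor}. Theorem \ref{thm:pointed} is proved in Section \ref{sec:pointed}, for genus $15$ in \S\ref{ss:15}, for genus $14$ in \S\ref{ss:14} and for genus $13$ in \S\ref{ss:13}. In Section \ref{sec:singular} we complete the proof of Theorem \ref{thm:pencils}.

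\section{Rational Connectedness}\label{sec:rc}

\subsection{The Maximal Rationally Connected Fibration}

Let $X$ be a normal projective variety with quotient singularities. Choose smooth projective varieties $X'$ and $T$, a birational morphism $p:X'\to X$, and a model $q:X'\to T$ of the maximal rationally connected fibration of Campana and Koll\'ar--Miyaoka--Mori \cite[IV.5]{Ko}. Then $X$ is uniruled if and only if $\dim T<\dim X$, and $X$ is rationally connected if and only if $T$ is a point. By \cite{GHS}, the variety $T$ is not uniruled.

Call $t\in T$ \emph{good} if no rational curve of $T$ passes through it. A very general point of $T$ is good. Put
$$X_t=p(q^{-1}(t)),\qquad f=q\circ p^{-1}:X\dashrightarrow T.$$
The next lemma says that the familiar properties of the fibration survive on the singular variety $X$.

\begin{lemma}\label{lem:mrc}
Let $t$ be good. Then $p^{-1}(X_t)=q^{-1}(t)$, the map $f$ is regular along $X_t$, and every rational curve in $X$ that meets $X_t$ is contained in $X_t$.
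\end{lemma}

\begin{proof}
Quotient singularities are log terminal, so the fibers of $p$ are rationally chain connected by the theorem of Hacon and McKernan \cite{HMcK}. A connected chain of rational curves meeting $q^{-1}(t)$ is mapped to $t$, because $t$ is good. This proves the first claim.

The closure of the graph of $f$ therefore has a single point over each point of $X_t$. By Zariski's main theorem, $f$ is regular there. Finally, $f$ maps a rational curve meeting $X_t$ either to $t$ or to a rational curve through $t$, and the second case is excluded.
\end{proof}

Call an irreducible closed subvariety $Z\subset X$ \emph{horizontal} if the closed set $q(p^{-1}(Z))$ equals $T$, that is, if $Z$ meets every $X_t$. By the lemma, $f$ is then defined at the generic point of $Z$, and $f|_Z$ is dominant. Hence a very general point of $Z$ lies on $X_t$ for a good $t$.

\subsection{Genus $16$}

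Let $X=\Mb_{16}$. We use three kinds of rational curves in its boundary. First, the gluing map $\xi:\Mb_{15,2}\to\Mb_{16}$ sends the curves $\Gamma_2$ to curves $R_0$ covering $\Delta_\irr$. By \eqref{eq:numbers},
\begin{equation}\label{eq:R0}
R_0\cdot\lambda=22,\qquad R_0\cdot\delta_\irr=145-2=143,\qquad R_0\cdot\delta_i=0\quad(1\leq i\leq 8).
\end{equation}
Second, attaching a fixed curve at a base point of a pencil of plane cubics gives curves $R_1$ covering $\Delta_1$. Third, for $2\leq i\leq8$, doing the same with a Lefschetz pencil of genus $i$ on a K3 surface gives curves $R_i$ covering $\Delta_i$; see \cite[\S2]{FP}. Their non-zero intersection numbers with the standard generators are
\begin{equation}\label{eq:Ri}
R_1\cdot(\lambda,\delta_\irr,\delta_1)=(1,12,-1),\qquad R_i\cdot(\lambda,\delta_\irr,\delta_i)=(i+1,6i+18,-1).
\end{equation}

By \cite[Thm. 1 and its proof]{FV26}, the class $K_{16}$ is not pseudo-effective and $X$ is uniruled. Thus $\dim T<\dim X$. Assume, for a contradiction, that $\dim T>0$.

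Let $\Theta$ be a general member of a very ample linear system on $T$, and put $P=p_*q^*\Theta$. As $|q^*\Theta|$ has no base points, $P$ is a non-zero effective divisor containing no boundary divisor. Write
$$P\equiv a\lambda-b_0\delta_\irr-\sum_{i=1}^8b_i\delta_i .$$
The class $\lambda$ is ample on the Satake compactification of $\MM_{16}$, whose boundary has codimension at least two. So some complete curve in $\MM_{16}$ meets $P$ without being contained in it, and therefore $a>0$.

Given a good $t$, we can choose $\Theta$ to miss $t$. Then $P\cap X_t=\emptyset$ by Lemma \ref{lem:mrc}. The class of $P$ does not depend on this choice, so
\begin{equation}\label{eq:zero}
P\cdot R=0\quad\text{for every curve $R\subset X_t$, when $t$ is good.}
\end{equation}

\begin{lemma}\label{lem:horizontal}
The divisor $\Delta_\irr$ is horizontal.
\end{lemma}

\begin{proof}
Suppose that no boundary divisor is horizontal. For very general $t$, the positive-dimensional variety $X_t$ then lies in $\MM_{16}$. A curve $R\subset X_t$ has $P\cdot R=a\,(\lambda\cdot R)>0$, contradicting \eqref{eq:zero}.

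So some boundary divisor is horizontal, and we may assume it is $\Delta_i$ with $i\geq1$. Let $z\in\Delta_i$ be very general and let $t=f(z)$. By Lemma \ref{lem:mrc}, a curve $R_i$ through $z$ lies in $X_t$. It meets $\Delta_\irr$ by \eqref{eq:Ri}. Such points $t$ are dense in $T$, and all belong to the closed set $q(p^{-1}(\Delta_\irr))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rc}]
By Lemma \ref{lem:horizontal}, a very general point of $\Delta_\irr$ lies on $X_t$ for a good $t$. A curve $R_0$ through this point lies in $X_t$, by Lemma \ref{lem:mrc}. Now \eqref{eq:R0} and \eqref{eq:zero} give $22a=143b_0$, that is,
$$a=\tfrac{13}{2}\,b_0,\qquad b_0>0.$$
For $i\geq1$ the curves $R_i$ cover $\Delta_i\not\subset P$, so $P\cdot R_i\geq0$. By \eqref{eq:Ri},
$$b_1\geq 12b_0-a=\tfrac{11}{2}b_0,\qquad b_i\geq(6i+18)b_0-(i+1)a=\tfrac{23-i}{2}b_0\quad(2\leq i\leq 8).$$
Therefore
$$K_{16}\equiv\frac{2}{b_0}P+\Big(\frac{2b_1}{b_0}-3\Big)\delta_1+\sum_{i=2}^8\Big(\frac{2b_i}{b_0}-2\Big)\delta_i$$
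is effective. This contradiction shows that $T$ is a point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take a resolution of $\Mb_{16}$ that is an isomorphism over the smooth locus. It is rationally connected. Hence it has no holomorphic forms of positive degree, and any finite set of its points lies on a rational curve \cite[IV.3]{Ko}. This gives the first two statements. For the last one, choose such a curve through the given moduli points, pull back the universal family over the locus of smooth curves without automorphisms, and compactify.
\end{proof}

\section{Uniruled Spaces of Pointed Curves}\label{sec:pointed}

In genus $15$ and $14$ we show that the canonical class is not pseudo-effective by testing it on curves that cover divisors, a method used for pointed curves in \cite{FV13}. In genus $13$ we construct rational curves directly.

\subsection{Genus $15$}\label{ss:15}

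The curves $\Gamma_3$ sweep out $\DD_{15}\subset\Mb_{15,3}$, and $\Gamma_3\cdot K_{15,3}=-1$ by \eqref{eq:KGamma}. Let $\Phi$ be a general fiber of $\Mb_{15,3}\to\Mb_{15,2}$. By \eqref{eq:forget}, $\Phi\cdot K_{15,3}=28$. We bound the degree of $\DD_{15}$ on both curves.

\begin{lemma}\label{lem:minusone}
One has $\Gamma_3\cdot\DD_{15}\geq-1$.
\end{lemma}

\begin{proof}
In this proof we work with the moduli stacks. Take an irreducible family of the pencils $\Gamma_3$ that sweeps out $\DD_{15}$, and pass to a general slice of its base. We obtain a $\pp^1$-bundle $\mathcal P\to\mathcal B$, with $\mathcal B$ smooth of dimension $43$, such that the first two sections define a generically finite dominant morphism $h:\mathcal P\to\Mb_{15,2}$.

The ramification divisor of $h$ has degree $-2-\Gamma_2\cdot K_{15,2}=0$ on the fibers of $\mathcal P\to\mathcal B$. After shrinking $\mathcal B$, we may therefore assume that $h$ is \'etale. The family of curves $\mathcal Y\to\mathcal P$ is then \'etale over $\Mb_{15,3}$, so the pull-back of $\DD_{15}$ to $\mathcal Y$ is reduced. It equals $\mathcal E_3+\mathcal E'$, where $\mathcal E_3$ is the third section and $\mathcal E'$ is an effective divisor not containing $\mathcal E_3$. On a general surface $Y$ of the family, $E_3\not\subset\mathcal E'$. Hence
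$$\Gamma_3\cdot\DD_{15}=E_3\cdot(\mathcal E_3+\mathcal E')\geq E_3^2=-1.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:35}
One has $\Phi\cdot\DD_{15}\geq35$.
\end{lemma}

\begin{proof}
Let $C$ be a general curve of genus $15$. It has gonality $9$, and the locus $C^1_9\subset C_9$ of moving divisors is a $\pp^1$-bundle over the smooth irreducible curve $W^1_9(C)$. Its class is $\theta^7/7!-x\theta^6/6!$, see \cite[VII.5]{ACGH}. For general $x_1,x_2\in C$, the number of divisors $Z\in C_7$ with $x_1+x_2+Z\in C^1_9$ is thus
$$[C^1_9]\cdot x^2=\binom{15}{7}-\binom{15}{6}=1430.$$
They are distinct, by generic smoothness. For dimension reasons each $x_1+x_2+Z$ is a reduced fiber of a simply branched pencil. So each of the seven points of $Z$ gives a point of $\Phi\cap\DD_{15}$.

We claim that two different divisors $Z,Z'$ have at most three points in common. Otherwise we can write
$$x_1+x_2+Z=G+U,\qquad x_1+x_2+Z'=G+U',\qquad \deg G=6,\quad\deg U=\deg U'=3.$$
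The corresponding pencils $A,A'$ are different and free of base points. Hence $M=A(U')=A'(U)$ has at least three sections, so it belongs to the finite set $W^2_{12}(C)$.

As $W^2_{11}(C)=\emptyset$, the bundle $M$ defines a morphism $C\to\pp^2$. This morphism is birational onto its image, since $C$ has gonality $9$ and is not a multiple cover of an irrational curve. The divisor $U'$ lies in one of its fibers, because $h^0(M(-U'))=2$. There are only finitely many such divisors of degree three. So $A=M(-U')$ belongs to a finite set that depends only on $C$. This is impossible when $(x_1,x_2)$ is general, and the claim follows.

Let $N$ be the number of points in the union of all the $Z$. By the claim,
$$\binom N4\geq1430\binom74=50050>46376=\binom{34}{4}.$$
Thus $N\geq35$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pointed} for $g=15$]
Put $\gamma=\Phi+35\,\Gamma_3$. A prime divisor other than $\DD_{15}$ has non-negative degree on $\Phi$ and on $\Gamma_3$, and $\gamma\cdot\DD_{15}\geq0$ by the two lemmas. So $\gamma$ is non-negative on every pseudo-effective class. But $\gamma\cdot K_{15,3}=28-35<0$.
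\end{proof}

\subsection{Genus $14$}\label{ss:14}

Two of the four marked points will be base points of the pencil, and the other two will move on $Y$. The use of moving points is due to Agostini and Barros \cite[\S2]{AB}. Here it only gives a curve class of canonical degree zero, and the contradiction will come from the multiplicities of $K_{14,4}$ along the boundary.

Throughout this subsection the curve $B$, the surface $S$ and the pencil are very general. We denote the pull-back of a class from $S$ to $Y$ by the same letter. By \eqref{eq:B},
\begin{equation}\label{eq:Y}
2K_Y-F=B+3\sum E_i,\qquad K_Y\cdot B=14,\qquad F\cdot B=28.
\end{equation}
The class $B$ is nef, since $B$ is irreducible and $B^2=0$.

\begin{lemma}\label{lem:BN}
One has $\Gamma_2\cdot\DD_{14}>0$.
\end{lemma}

\begin{proof}
The closure in $\Mb_{15}$ of the locus of $8$-gonal curves is a divisor, whose class is a positive multiple of $18\lambda-\frac83\delta_\irr-\cdots$ by \cite{HM}. It does not contain the general irreducible curve with two nodes. Its pull-back under the gluing map $\Mb_{14,2}\to\Mb_{15}$ is therefore an effective divisor not containing $\Delta_\irr$.

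At an interior point $[C,x_1,x_2]$ of this pull-back, $x_1+x_2$ is contained in a divisor of a $g^1_8$. Curves with a $g^1_7$ have codimension two in $\MM_{14}$, and the space of pairs $(C,g^1_8)$ is irreducible. So the only component meeting the interior is $\DD_{14}$. The other components are disjoint from $\Gamma_2$. By \eqref{eq:numbers}, the degree of the pull-back on $\Gamma_2$ is a positive multiple of $18\cdot21-\frac83(140-2)=10$.
\end{proof}

The base changes of the moduli stacks $\Mb_{14,3}$ and $\Mb_{14,4}$ along $\Gamma_2:\pp^1\to\Mb_{14,2}$ are the surface $Y$ and an irreducible threefold $W$. Let
$$j:Y\to\Mb_{14,3},\qquad u:W\to\Mb_{14,4}$$
be the natural maps. The third and fourth points give morphisms $p_3,p_4:W\to Y$, and $(p_3,p_4):W\to Y\times_{\pp^1}Y$ is birational.

\begin{lemma}\label{lem:pullback}
The pull-backs $j^*$ and $u^*$ send pseudo-effective classes to pseudo-effective classes.
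\end{lemma}

\begin{proof}
The surfaces $j(Y)$ sweep out the preimage of $\DD_{14}$, which is a prime divisor. By Lemma \ref{lem:BN} its class pulls back to a positive multiple of $F$. Choose one prime divisor in each of the countably many other classes of prime divisors. None of them contains a very general $j(Y)$, so their pull-backs are effective. The proof for $u$ is the same.
\end{proof}

\begin{lemma}\label{lem:zariski}
If $M=B+\sum c_iE_i$ is pseudo-effective on $Y$, with $c_i\in\mathbb R$, then $c_1\geq0$.
\end{lemma}

\begin{proof}
Let $R\neq B$ be an irreducible curve on $S$ with $R\cdot B=0$. By the Hodge index theorem, either $R^2<0$ or $R$ is numerically proportional to $B$. In the second case $mR\sim m'B$ for some $m,m'>0$, as $S$ is simply connected. Since $R\cap B=\emptyset$, the bundle $\OO_B(B)$ would be torsion, which it is not. So only countably many curves on $S$ are orthogonal to $B$, and the very general point $x_1$ lies on none of them.

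Let $M=M^++M^-$ be the Zariski decomposition. Since $M\cdot B=0$ and $B$ is nef, $B$ is orthogonal to $M^+$ and to every component of $M^-$. By the Hodge index theorem $M^+$ is a multiple of $B$, so $M^+\cdot E_1=0$. By the first paragraph, every component of $M^-$ other than $E_1$ is disjoint from $E_1$. Hence $-c_1=M\cdot E_1\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pointed} for $g=14$]
Suppose that $K_{14,4}$ is pseudo-effective, and fix an $S_4$-invariant ample class $\mathcal A$. For rational $\epsilon>0$ write
$$K_{14,4}+\epsilon\mathcal A\equiv D_\epsilon+\partial_\epsilon,$$
where both terms are effective and $S_4$-invariant, $\partial_\epsilon$ is supported on the boundary, and $D_\epsilon$ has no boundary component. The coefficients of $\partial_\epsilon$ are bounded as $\epsilon\to0$, so along a subsequence it converges to an effective boundary divisor $\partial$. The class $D=K_{14,4}-\partial$ is pseudo-effective, and so is its restriction to each boundary divisor. Let $\beta$ and $\beta'$ be the coefficients in $\partial$ of the classes $\delta_{0:I}$ with $|I|=2$ and $|I|=3$, respectively.

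\emph{Step 1: $\beta\leq\frac32$.} By \eqref{eq:forget} and \eqref{eq:KGamma},
\begin{equation}\label{eq:jK}
j^*K_{14,3}=-5F+\omega_{Y/\pp^1}=K_Y-3F.
\end{equation}
Applying \eqref{eq:forget} once more, we get
$$u^*K_{14,4}=p_3^*(K_Y-3F)+p_4^*(K_Y+2F)+u^*(\delta_{0:134}+\delta_{0:234}),\qquad u^*\delta_{0:13}=p_3^*E_1-u^*\delta_{0:134}.$$
For $i=1,2$ the divisor $u^*\delta_{0:i34}$ is mapped by $p_4$ into $E_i$, so its product with $p_4^*B$ is zero.

The class $K_{14,4}-\beta\delta_{0:13}$ is pseudo-effective. Pull it back to $W$, intersect with the nef class $p_4^*B$, and push forward by $p_3$. By Lemma \ref{lem:pullback} the result is pseudo-effective on $Y$. By \eqref{eq:Y} it equals
$$28(K_Y-3F-\beta E_1)+70F=14\Big(B+3\sum E_i-2\beta E_1\Big).$$
Lemma \ref{lem:zariski} gives $3-2\beta\geq0$.

\emph{Step 2: $\beta=\frac32$ and $\beta'\leq4$.} Identify $\Delta_{0:14}$ with $\Mb_{14,3}$, the node being the first marked point. The classes $K_{14,4}$, $\delta_{0:14}$ and $\delta_{0:134}$ restrict to $K_{14,3}+\psi_1$, $-\psi_1$ and $\delta_{0:13}$. All other boundary classes restrict to effective classes. Restricting $D$, we see that
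$$K_{14,3}+(1+\beta)\psi_1-\beta'\delta_{0:13}$$
is pseudo-effective. We have $j^*\psi_1=F+E_1$ and $j^*\delta_{0:13}=E_1$. By \eqref{eq:jK} and Lemma \ref{lem:pullback}, the class
$$M=K_Y+(\beta-2)F+(1+\beta-\beta')E_1$$
is pseudo-effective on $Y$. Hence $M\cdot B=28\beta-42\geq0$, and with Step 1 we get $\beta=\frac32$. Then
$$2M=B+3\sum E_i+(5-2\beta')E_1,$$
and Lemma \ref{lem:zariski} gives $8-2\beta'\geq0$.

\emph{Step 3: $\beta'\geq1+3\beta$.} The divisor $\Delta_{0:123}\cong\Mb_{0,4}\times\Mb_{14,2}$ is covered by the curves $R=\Mb_{0,4}\times\{\mathrm{pt}\}$. The general one has degree $1$ on each of $\psi_1,\psi_2,\psi_3,\delta_{0:12},\delta_{0:13},\delta_{0:23}$, degree $-1$ on $\delta_{0:123}$, and degree $0$ on the other generators. Thus $R\cdot K_{14,4}=-1$, and
$$0\leq R\cdot D=-1-3\beta+\beta'.$$

Steps 2 and 3 give $\frac{11}2\leq\beta'\leq4$, a contradiction.
\end{proof}

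\subsection{Genus $13$}\label{ss:13}

Let $[C,x_1,\dots,x_6]\in\MM_{13,6}$ be general. Put $\Sigma=x_1+\dots+x_6$ and $L=\omega_C(-\Sigma)$. Since $\dim C^1_8=2$, we have $h^0(\OO_C(\Sigma+y+z))=1$ for all $y,z\in C$. So $L$ embeds $C$ in $\pp^6$ as a curve of degree $18$.

As in \cite{Be,Ba}, we make $\Sigma$ the base locus of a pencil by finding a surface on which $\OO_C(\Sigma)$ is the normal bundle of $C$. We will not need this surface to be smooth.

\begin{lemma}\label{lem:13}
There are four quadrics containing $C$ whose intersection $S$ has dimension two and is smooth at the general point of $C$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:pencils} and \eqref{eq:numbers}, the pencil of genus $14$ has an irreducible member $C_0$ with exactly one node. It is non-degenerate, because $H\cdot(H-C_0)<0$. The bundle $A_0=\omega_{C_0}(-1)=\OO_{C_0}(C_0)$ is globally generated, with $h^0(A_0)=2$.

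Let $\nu:C'\to C_0$ be the normalization, let $y,z$ be the points over the node, and put $L'=\nu^*\OO(1)$. Then $C'$ has genus $13$, and $\omega_{C'}\otimes L'^{-1}=\nu^*A_0(-y-z)$. The sections of this bundle are the sections of $A_0$ vanishing at the node, so they form a one-dimensional space. Thus $L'=\omega_{C'}(-\Sigma')$ with $\Sigma'$ effective of degree six, and $H^0(L')=H^0(\OO_{\pp^6}(1))$.

Deform $(C',\Sigma')$ to the general pair $(C,\Sigma)$ over a smooth curve. Near the special point, the multiplication maps $\mathrm{Sym}^2H^0(L)\to H^0(L^2)$ form a morphism of vector bundles of ranks $28$ and $24$. Its kernel contains a subbundle of rank four, whose special fiber consists of quadrics through $C_0$. By \eqref{eq:five}, this four-dimensional space and one further quadric cut out the reduced curve $C_0\cup B$. So the four quadrics cut out a surface that is smooth at the general point of $C_0$. Both properties are open in the family.
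\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pointed} for $g=13$]
The surface $S$ of Lemma \ref{lem:13} is Gorenstein, with $\omega_S=\OO_S(1)$ and $H^1(\OO_S)=0$. We move $C$ on it as a generalized divisor in the sense of \cite{Ha}. Let $\iota:\mathcal I\hookrightarrow\OO_S$ be the ideal of $C$, and put $\mathcal N=\mathcal Hom(\mathcal I,\OO_S)$. Since $\mathcal Ext^1(\OO_C,\OO_S)=\omega_C(-1)=\OO_C(\Sigma)$, there is an exact sequence
$$0\to\OO_S\overset{\iota}{\to}\mathcal N\to\OO_C(\Sigma)\to0.$$
Lift the section of $\OO_C(\Sigma)$ that vanishes on $\Sigma$ to $\sigma\in H^0(\mathcal N)$. Then $\mathcal N/(\iota,\sigma)\cong\OO_\Sigma$.

By the local criterion for flatness, there is a neighborhood $U\subset\mathbb A^1$ of $0$ over which the maps $\iota+t\sigma:\mathcal I\to\OO_S$ are injective and define a flat family of smooth curves $C_t\subset S$. It specializes to $C$ at $t=0$. The same exact sequence for $C_t$ gives $\mathcal N/(\iota+t\sigma)\cong\omega_{C_t}(-1)$. The section of this line bundle induced by $\sigma$ has cokernel $\OO_\Sigma$, so $\Sigma\subset C_t$. We obtain a morphism
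$$U\to\MM_{13,6},\qquad t\mapsto[C_t,x_1,\dots,x_6].$$
It remains to show that $[C_t]\in\MM_{13}$ is not constant, since this gives uniruledness for all $n\leq6$.

Suppose it is constant. As in \cite[Lemma 1.2]{Ba}, this forces the surface to be ruled. Indeed, $C$ has no automorphisms, so the family is $C\times U$. Near a general point of $C$ the surface $S$ is smooth, $\mathcal I=(s)$, and $C_t$ has equation $s+t\sigma(s)=0$ with $\sigma(s)$ a unit. Hence $C\times U$ maps birationally onto the component $S_1$ of $S$ that contains $C$.

The surface $S_1\subset\pp^6$ is non-degenerate, of degree $e\leq16$. By Castelnuovo's bound, its general hyperplane section has geometric genus at most $21$. This section dominates $C$, and a multiple cover of $C$ has genus at least $25$. So it is birational to $C$, and the rulings of $S_1$ are lines. Thus $S_1$ is the birational image of $\pp(\mathcal E)$, where $\mathcal E$ is a bundle of rank two and degree $e$ on $C$, generated by a seven-dimensional space $V\subset H^0(\mathcal E)$.

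Since $C$ has no $g^6_{16}$, we have $h^0(\det\mathcal E)\leq6$. The Grassmannian $G(2,V)$ has dimension ten, so the kernel of $\bigwedge^2V\to H^0(\det\mathcal E)$ contains a non-zero decomposable vector. This gives an exact sequence
$$0\to M\to\mathcal E\to Q\to0,$$
with $M,Q$ line bundles, $h^0(M)\geq2$ and $Q$ globally generated. The gonality of $C$ is $8$. If $Q$ were non-trivial, both $M$ and $Q$ would have degree $8$, and then $h^0(\mathcal E)\leq4$. So $Q$ is trivial and $S_1$ is a cone.

The curve $C\subset S_1$ is a section of the ruling. Projection from the vertex therefore maps it birationally onto a curve of degree $e\leq16$. But a birational projection of a smooth curve of degree $18$ from a point has degree at least $17$. This contradiction completes the proof.
\end{proof}

\section{Singular Members of the Pencils}\label{sec:singular}

We prove Theorem \ref{thm:pencils} for $g=14$. Let $\widetilde\pp$ be the blow-up of $\pp^6$ along $B$, with exceptional divisor $E_B$. The seven quadrics through $B$ define a morphism $\phi:\widetilde\pp\to\pp^6$. Four general sections of the globally generated rank five bundle $N_B^\vee(2)$ are independent at every point of $B$. Together with Bertini's theorem, this shows that four general quadrics through $B$ meet in a smooth surface $S$, isomorphic to the preimage of a general plane $\Pi\subset\pp^6$. The net $|C|$ is free of base points and defines $\phi|_S:S\to\Pi$, of degree $C^2=8$.

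\begin{lemma}\label{lem:finite}
The morphism $\phi|_S$ is finite.
\end{lemma}

\begin{proof}
Otherwise a general plane meets the locus over which $\phi$ has positive-dimensional fibers. Then $\phi$ contracts a prime divisor $G\equiv aH-bE_B$ onto a fourfold. By Bertini's theorem $G_S=G\cap S$ is a non-empty reduced curve, and it is contracted by $\phi$. So $C\cdot G_S=18a-28b=0$, and $G_S\equiv k(14H-9B)$ for an integer $k$. By \eqref{eq:B},
$$H\cdot G_S=98k>0,\qquad G_S^2=-392k^2.$$
By adjunction, every irreducible curve $R\subset S$ satisfies $R^2\geq-2-H\cdot R\geq-3H\cdot R$. Summing over the components of $G_S$ gives $-392k^2\geq-294k$, which is false for $k\geq1$.
\end{proof}

The next argument is the one used in genus $15$ in \cite[Lemma 4.13]{BV}.

\begin{lemma}\label{lem:versal}
For every reduced $C'\in|C|$ one has $H^1(T_{\pp^6}|_{C'})=0$.
\end{lemma}

\begin{proof}
Since $H\cdot(H-C)<0$, we have $h^0(\OO_S(H-C))=0$. As $h^0(\OO_S(C))=3=\chi(\OO_S(C))$, Serre duality gives $h^1(\OO_S(H-C))=0$. Therefore
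$$H^0(\OO_{C'}(H-C))\cong H^1(\OO_S(H-2C))$$
for every $C'\in|C|$. For the general member the left side is $H^0(\omega_C\otimes A^{-2})$, which vanishes by the Gieseker--Petri theorem. So it vanishes for all $C'$.

By the Euler sequence, $H^1(T_{\pp^6}|_{C'})$ is dual to the kernel of
$$H^0(\OO_{\pp^6}(1))\otimes H^0(\OO_{C'}(C))\to H^0(\omega_{C'}).$$
The curve $C'$ is non-degenerate, and $\OO_{C'}(C)$ is globally generated with two sections. By the base point free pencil trick, this kernel embeds in $H^0(\OO_{C'}(H-C))=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pencils} for $g=14$]
It is enough to show that all but finitely many members of $|C|$ are irreducible with at most one node as singularity, since a general pencil avoids a finite set. By Lemma \ref{lem:finite}, a multiple component of a member lies in the ramification divisor of $\phi|_S$ and maps onto the corresponding line. So only finitely many members are non-reduced.

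Let $\mathcal V$ be the irreducible variety of triples $(B,S,C')$, with $(B,S)$ general and $C'\in|2H-B|$ reduced. By Verra's theorem, $\mathcal V$ dominates a component $\mathcal H$ of the Hilbert scheme of $\pp^6$. By \eqref{eq:five}, the curve $C'$ determines $B$, and the possible surfaces $S$ form an open subset of a $\pp^4$. So all non-empty fibers of $\mathcal V\to\mathcal H$ have dimension four.

By Lemma \ref{lem:versal}, the Hilbert scheme is smooth at $[C']$ and maps smoothly to the versal deformation space of $C'$. The singularities of $C'$ are planar. In this deformation space, the curves that are neither smooth nor one-nodal therefore form a subset of codimension at least two. The same then holds in $\mathcal H$ near $[C']$, and hence in $\mathcal V$. For general $(B,S)$, such curves thus form a finite subset of the plane $|C|$.

Finally, suppose that a one-nodal member is reducible, say $C_1+C_2$ with $C_1\cdot C_2=1$. Put $d_i=C\cdot C_i$. Then $d_i\geq1$ by Lemma \ref{lem:finite}, $d_1+d_2=8$, and $C_i^2=d_i-1$. The Hodge index theorem gives $d_i^2\geq8(d_i-1)$, so we may assume $d_1=1$. Then $C_1$ maps isomorphically onto a line and $C_1^2=0$. Adjunction gives $H\cdot C_1=-2$, which is absurd.
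\end{proof}

\begin{thebibliography}{ACGH}

\bibitem[AB]{AB} D. Agostini and I. Barros, \emph{Pencils on surfaces with normal crossings and the Kodaira dimension of $\Mb_{g,n}$}, Forum Math. Sigma \textbf{9} (2021); arXiv:2008.12826.

\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of algebraic curves, I}, Springer, 1985.

\bibitem[Ba]{Ba} I. Barros, \emph{Uniruledness of strata of holomorphic differentials in small genus}, Adv. Math. \textbf{333} (2018), 670--693.

\bibitem[Be]{Be} L. Benzo, \emph{Uniruledness of some moduli spaces of stable pointed curves}, J. Pure Appl. Algebra \textbf{218} (2014), 395--404.

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

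\bibitem[BV]{BV} A. Bruno and A. Verra, \emph{$\MM_{15}$ is rationally connected}, in: Projective varieties with unexpected properties, de Gruyter, 2005, 51--65; arXiv:math/0501455.

\bibitem[EH]{EH} D. Eisenbud and J. Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\geq23$}, Invent. Math. \textbf{90} (1987), 359--387.

\bibitem[FJP]{FJP} G. Farkas, D. Jensen and S. Payne, \emph{The Kodaira dimensions of $\Mb_{22}$ and $\Mb_{23}$}, arXiv:2005.00622.

\bibitem[FP]{FP} G. Farkas and M. Popa, \emph{Effective divisors on $\Mb_g$, curves on K3 surfaces, and the slope conjecture}, J. Algebraic Geom. \textbf{14} (2005), 241--267.

\bibitem[FV13]{FV13} G. Farkas and A. Verra, \emph{The classification of universal Jacobians over the moduli space of curves}, Comment. Math. Helv. \textbf{88} (2013), 587--611.

\bibitem[FV20]{FV20} G. Farkas and A. Verra, \emph{On the Kodaira dimension of the moduli space of curves of genus 16}, arXiv:2008.08852.

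\bibitem[FV26]{FV26} G. Farkas and A. Verra, \emph{The moduli space of curves of genus 16 is uniruled}, arXiv:2610.12364.

\bibitem[GHS]{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[HMcK]{HMcK} C. Hacon and J. McKernan, \emph{On Shokurov's rational connectedness conjecture}, Duke Math. J. \textbf{138} (2007), 119--136.

\bibitem[HM]{HM} J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. \textbf{67} (1982), 23--88.

\bibitem[Ha]{Ha} R. Hartshorne, \emph{Generalized divisors on Gorenstein schemes}, K-Theory \textbf{8} (1994), 287--339.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Lo]{Lo} A. Logan, \emph{The Kodaira dimension of moduli spaces of curves with marked points}, Amer. J. Math. \textbf{125} (2003), 105--138.

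\bibitem[Ts]{Ts} D. Tseng, \emph{On the slope of the moduli space of genus 15 and 16 curves}, arXiv:1905.00449.

\bibitem[Ve]{Ve} A. Verra, \emph{The unirationality of the moduli spaces of curves of genus 14 or lower}, Compos. Math. \textbf{141} (2005), 1425--1444.

\end{thebibliography}

\end{document}
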